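\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\www}{\widetilde}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dd}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Maxwell's equations in birefringent media]
{Calder\'on problem for Maxwell's equations in birefringent media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a generic smooth anisotropic dielectric in three dimensions,
with no relation between its permittivity and its permeability, is determined
up to one change of variables by the Dirichlet-to-Neumann map on an interval
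of frequencies. If the permeability is known, then data on an arbitrary
subboundary determine the permittivity tensor itself. The same holds for the
conductivity tensor of a conductor. The proof combines the recent solution of
the scalar anisotropic Calder\'on problem with a new rigidity theorem.
\end{abstract}

\maketitle

Let $\Omega\subset\R^3$ be a bounded domain whose boundary is smooth and
connected, with the outward unit normal $\nu$. At a frequency $\omega\ne0$,
$\im\omega\ge0$, the electric field $E$ and the magnetic field $H$ satisfy
\begin{equation}\label{max}
\curl E-i\omega\mu H=0,\qquad \curl H+i\omega\gamma E=0\quad\mbox{in }\Omega,
\qquad \gamma=\epsilon+\frac{i\sigma}{\omega}.
\end{equation}
By a {\it tensor} we mean a real symmetric positive definite $3\times3$ matrix
of class $C^\infty(\overline\Omega)$. The permittivity $\epsilon$ and the
permeability $\mu$ are tensors. The medium is a {\it dielectric} if
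$\sigma=0$ and a {\it conductor} if $\sigma$ is a tensor. We treat the two
cases together by putting
$$
a=\epsilon\quad\mbox{for a dielectric},\qquad a=\sigma\quad\mbox{for a conductor}.
$$

Fix a nonempty open set $\www\Gamma\subset\partial\Omega$, possibly all of
$\partial\Omega$, and put $\Gamma_0=\partial\Omega\setminus\www\Gamma$.
For smooth tangential fields $f$ with $\supp f\subset\www\Gamma$, the
Dirichlet-to-Neumann map is
$$
\Lambda(\omega)f=\nu\times H|_{\www\Gamma},\qquad\mbox{where $(E,H)$ solves
(\ref{max}) and }\nu\times E|_{\partial\Omega}=f .
$$
It is defined outside a discrete set of frequencies. Let $F$ be a
diffeomorphism of $\overline\Omega$ with $F=\id$ on $\www\Gamma$. Then
$\Lambda(\omega)$ does not change if each of the coefficients
$M=\epsilon,\mu,\sigma$ is replaced by
$$
F_*M=\left(\frac{DF\,M\,DF^T}{\det DF}\right)\circ F^{-1}.
$$
The anisotropic Calder\'on problem for (\ref{max}) asks whether this is the
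only ambiguity. We answer it for the following media.

\medskip
{\bf Definition.} {\it A point $x\in\overline\Omega$ is biaxial if
$\mu(x)^{-1}a(x)$ has three distinct eigenvalues. A plane is optic at $x$ if the
restrictions to it of the quadratic forms $a(x)^{-1}$ and $\mu(x)^{-1}$ are
proportional. A smooth surface is optic if its tangent plane is optic at each
of its points. The pair $(a,\mu)$ is regular if

{\rm(A1)} the biaxial points of $\Omega$ form a connected dense set, and
$\www\Gamma$ contains a biaxial point;

{\rm(A2)} $\overline\Omega$ contains no piece of an optic surface.}
\medskip

For a dielectric, the normals to the optic planes are the optic axes of crystal
optics. The regular pairs contain an open dense subset of all smooth pairs, and
also of the pairs with a given constant $\mu$ (Proposition \ref{generic}).
Our main result is the following.

\medskip
{\bf Theorem 1.} {\it Consider two dielectrics or two conductors. Assume that
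$(a_1,\mu_1)$ is regular and that $\mu_1=\mu_2$ in a neighborhood of $\Gamma_0$
(which is no condition if $\www\Gamma=\partial\Omega$). Suppose that
\begin{equation}\label{data}
\Lambda_1(\omega)=\Lambda_2(\omega)\quad\mbox{on a set of frequencies with a
finite accumulation point}.
\end{equation}
Then there is a smooth diffeomorphism $G$ of $\overline\Omega$ such that
$$
G|_{\partial\Omega}=\id,\qquad a_2=G_*a_1,\qquad \mu_2=G_*\mu_1 .
$$
If $\mu_1=\mu_2$ in $\Omega$, then $a_1=a_2$ in $\Omega$.}
\medskip

No analyticity, smallness or condition on the rays is assumed, and the second
medium need not be regular. By the Laplace transform, the theorem also applies
to time-dependent boundary data given for all positive times. In a
non-magnetic medium it determines all six entries of the permittivity or of the
conductivity, which electrostatic data cannot do.

The zero-frequency limit of (\ref{max}) contains the scalar equations
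$\dd(a\nabla v)=0$ and $\dd(\mu\nabla u)=0$. The scalar uniqueness theorem of
the recent preprint \cite{O}, stated in Step 1, therefore determines $a$ up to
one diffeomorphism and $\mu$ up to another. This says nothing about the
position of $a$ relative to $\mu$, on which the wave speeds and the
birefringence depend. The contribution of this paper is that the two
diffeomorphisms coincide. The proof of this fact does not use \cite{O}.

\medskip
{\bf Theorem 2.} {\it Consider two dielectrics or two conductors such that
$(a_1,\mu_1)$ is regular, $\mu_2=\mu_1$ and $a_2=F_*a_1$, where $F$ is a smooth
diffeomorphism of $\overline\Omega$ with $F=\id$ on $\www\Gamma$.
If (\ref{data}) holds, then $F=\id$.}
\medskip

For isotropic media at a fixed frequency, uniqueness is due to Ola,
P\"aiv\"arinta and Somersalo \cite{OPS}. Partial data were treated by Caro, Ola
and Salo \cite{COS} and, for a wave guide and an arbitrary subboundary, by
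Imanuvilov and Yamamoto \cite{IY}. For smooth anisotropic media, Kurylev, Lassas
and Somersalo \cite{KLS} solved the time-dependent problem, and Kenig, Salo and
Uhlmann \cite{KSaU} solved the fixed-frequency problem in admissible
geometries. Both works assume that $\epsilon$ and $\mu$ are proportional, so
that there is no birefringence. For independent tensors, Holman and Torega
\cite{HT} studied the determination at the boundary. We know of no earlier
interior uniqueness theorem for generic smooth birefringent media. We do not
treat a single frequency, general non-regular pairs, or the permittivity of a
conductor.

The proof of Theorem 2 rests on one observation. If two elliptic operators have
non-proportional principal parts, then locally there is a strictly pseudoconvex
weight for the first whose negative is strictly pseudoconvex for the second.
For a single operator this is impossible, and one has to use the limiting
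Carleman weights of \cite{KSjU}, which exist only in special geometries.
Our weights exist only in small balls. Step 4 shows that the information in the
data can be localized to such balls. It is a continuation argument of Hartogs
type for an operator acting on local solutions. We owe the use of such
operators to \cite{O}, where they are built from separately harmonic kernels for
two metrics that agree on an open set. The low-frequency limit was used in
inverse problems by Lassas \cite{La}.

\medskip
{\bf Notations.} We write $x=(x',x_3)$, $e_3=(0,0,1)$ and
$P_Mu=\dd(M\nabla u)$. The open ball is $\BB(x,r)$, and $\BB_r=\BB(0,r)$. The
product $\xi\cdot\zeta$ and the $L^2$ pairing $(\cdot,\cdot)$ are bilinear, and
$\|\cdot\|_U$ is the norm of $L^2(U)$. For an orientation preserving
bi-Lipschitz map $F$ we put
$$
F^*E=DF^T(E\circ F),\qquad F^\sharp B=(\det DF)\,DF^{-1}(B\circ F).
$$
Then $\curl F^*E=F^\sharp\curl E$ and $M F^*E=F^\sharp((F_*M)E)$, and $F^\sharp$
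preserves divergence-free fields. With these rules our equations, and the
notions of a biaxial point and an optic plane, are invariant under changes of
coordinates. To {\it rescale at $p$ by $r$} means to use the variable $(x-p)/r$
and the coefficients $M(p+r\,\cdot)$.

We use unique continuation for $P_M$ freely. It also applies to fields with
$\curl H=0$ and $\dd MH=0$, since they are locally gradients. We also use the
Runge theorem \cite{Lax,Ma}: if $U$ is an open star-shaped subset of a ball,
then each solution of $P_Mu=0$ in $U$ is a limit in $C^\infty(U)$ of solutions in
the ball.

\section{\bf Step 1: Reduction to a static problem.}

Let $H_0(\curl)$ be the space of $L^2$ fields with curl in $L^2$ and with zero
tangential trace, and let $\mathcal X_M=\{\psi\in H_0(\curl);\ \dd M\psi=0\}$.
In a smooth bounded domain with connected boundary we have
\begin{equation}\label{hodge}
H_0(\curl)=\mathcal X_M\oplus\nabla H^1_0,\qquad
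\|\psi\|_{H^1}\le C\|\curl\psi\|_{L^2}\quad\mbox{for }\psi\in\mathcal X_M .
\end{equation}
Moreover, div-curl systems with smooth data and with a prescribed tangential or
normal trace have solutions that are smooth up to the boundary. See
\cite{DL,We}. In particular, for each smooth tangential field $f$ on
$\partial\Omega$ the problem
\begin{equation}\label{static}
\curl\mu_j^{-1}\curl E=0,\quad \dd a_jE=0\quad\mbox{in }\Omega,\qquad
\nu\times E|_{\partial\Omega}=f
\end{equation}
has a unique smooth solution $E_j^f$. We put $H_j^f=\mu_j^{-1}\curl E_j^f$.

\begin{proposition}\label{limit}
If (\ref{data}) holds and $\supp f\subset\www\Gamma$, then
\begin{equation}\label{sdata}
\nu\times H_1^f=\nu\times H_2^f,\qquad \nu\cdot a_1E_1^f=\nu\cdot a_2E_2^f
\qquad\mbox{on }\www\Gamma .
\end{equation}
\end{proposition}

{\bf Proof.} We omit the index $j$. System (\ref{max}) is equivalent to
\begin{equation}\label{second}
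\curl\mu^{-1}\curl E=s(\omega)a(\omega)E,
\end{equation}
where $(s(\omega),a(\omega))$ equals $(\omega^2,\epsilon)$ for a dielectric and
$(i\omega,\sigma-i\omega\epsilon)$ for a conductor. For $\omega\ne0$ the boundary
value problem says that $E-E^f\in H_0(\curl)$ and
$$
(\mu^{-1}\curl E,\curl\psi)-s(\omega)(a(\omega)E,\psi)+(a(\omega)E,\nabla p)=0
\quad\forall\psi\in\mathcal X_a,\ \forall p\in H^1_0 .
$$
For $\omega=0$ this is (\ref{static}). Write $E-E^f=w+\nabla q$ as in
(\ref{hodge}). The form
$(\mu^{-1}\curl w,\curl\psi)+(a(\omega)\nabla q,\nabla p)$ defines an invertible
operator in a half-plane $\im\omega>-c$, $c>0$. The remaining terms are compact
by (\ref{hodge}), and they vanish at $\omega=0$. By the analytic Fredholm
theorem, $E(\omega)$ is meromorphic in this half-plane and holomorphic at $0$,
with $E(0)=E^f$.

By (\ref{data}) and the identity theorem, the traces
$\nu\times\mu^{-1}\curl E(\omega)$ of the two media agree on $\www\Gamma$ for all
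small $\omega$. We take the surface divergence and use (\ref{second}). Then the
traces $\nu\cdot a(\omega)E(\omega)$ also agree for small $\omega\neq0$. Finally
we let $\omega\to0$. The fields $\mu^{-1}\curl E(\omega)$ and $a(\omega)E(\omega)$
converge in $H(\curl)$ and $H(\dd)$ respectively, so the traces converge.
$\blacksquare$

\medskip
The following is Theorem 1.1 and Corollary 1.2 of \cite{O}, written for the
metrics $(\det M_j)M_j^{-1}$.

\medskip
{\bf Theorem A} (\cite{O}). {\it Let $M_1,M_2$ be tensors and let
$\Gamma\subset\partial\Omega$ be nonempty and open. Suppose that for every
$g\in C_0^\infty(\Gamma)$ the solutions of $P_{M_j}u_j=0$,
$u_j|_{\partial\Omega}=g$, satisfy
$\nu\cdot M_1\nabla u_1=\nu\cdot M_2\nabla u_2$ on $\Gamma$. Then $M_2=F_*M_1$ for
a smooth diffeomorphism $F$ of $\overline\Omega$ with $F|_\Gamma=\id$.}

\begin{proposition}
Theorem 1 follows from Theorem 2 and Theorem A.
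\end{proposition}

{\bf Proof.} First we extend the magnetic data to $\partial\Omega$ by an argument
of the type used in \cite{DEHKN}. The permeabilities agree in a collar over an
open set $\Gamma_1\supset\Gamma_0$. Since $\partial\Omega$ is connected, each
component of $\Gamma_1$ meets $\www\Gamma$. The trace $\nu\cdot\mu_jH_j^f$ depends
only on $f$. Hence unique continuation gives, for any $f$,
\begin{equation}\label{impl}
\nu\times(H_1^f-H_2^f)|_{\www\Gamma}=0\quad\Longrightarrow\quad
\nu\times(H_1^f-H_2^f)|_{\partial\Omega}=0 .
\end{equation}
By (\ref{sdata}), (\ref{impl}) and Green's formula, the two symmetric forms
$(\mu_jH_j^f,H_j^{f'})$ agree if $\supp f\subset\www\Gamma$ and $f'$ is arbitrary.
We exchange $f$ and $f'$ and see that the hypothesis of (\ref{impl}) holds for
all $f$. So does the conclusion.

Let $u_1\in C^\infty(\overline\Omega)$ and $P_{\mu_1}u_1=0$. Since
$\partial\Omega$ is connected, $\mu_1\nabla u_1=\curl A$ with a smooth $A$. For
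$f=\nu\times A$ we have $H_1^f=\nabla u_1$. The field $H_2^f-\nabla u_1$, extended
by zero, is curl-free in $\R^3$. Hence $H_2^f=\nabla u_2$ with $u_2=u_1$ on
$\partial\Omega$. Moreover $P_{\mu_2}u_2=0$ and
$\nu\cdot\mu_2\nabla u_2=\nu\cdot\mu_1\nabla u_1$. Theorem A gives
$\mu_2=G_*\mu_1$ with $G|_{\partial\Omega}=\id$. If $\mu_1=\mu_2$, we simply take
$G=\id$. We transform the second medium by $G^{-1}$, which does not change
$\Lambda_2$. Now $\mu_1=\mu_2$, and we have to show that $a_1=a_2$.

For $g\in C_0^\infty(\www\Gamma)$ and $f=\nu\times\nabla g$ we have
$E_j^f=\nabla v_j$, where $P_{a_j}v_j=0$ and $v_j|_{\partial\Omega}=g$. By
(\ref{sdata}) and Theorem A, $a_2=F_*a_1$ with $F|_{\www\Gamma}=\id$. By Theorem 2,
$F=\id$. $\blacksquare$

\section{\bf Step 2: Construction of the operator $\mathcal R$.}

From now on we work under the assumptions of Theorem 2, and we write $a=a_1$,
$\mu=\mu_1$. By (A1) and (A2) there is a biaxial point $p_0\in\www\Gamma$ at which
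the tangent plane is not optic. We push the boundary outwards near $p_0$. This
gives a smooth domain $\www\Omega\supset\Omega\cup\{p_0\}$ with connected boundary
such that $D=\www\Omega\setminus\overline\Omega$ is connected and
$\overline D\cap\partial\Omega\subset\www\Gamma$. We extend $a$ and $\mu$ as smooth
tensors, and we extend $F$ by the identity. Then $F$ is a bi-Lipschitz map of
$\www\Omega$ onto itself. Let
$$
W=\mbox{the component of the interior of }\{x\in\www\Omega;\ F(x)=x\}
\mbox{ which contains }D .
$$

By (\ref{hodge}), $\mathcal Y=\curl H_0(\curl;\www\Omega)$ is closed in
$L^2(\www\Omega)$. For a field $m\in L^2(\www\Omega)$ we define $B_m\in\mathcal Y$ by
$$
(\mu^{-1}B_m,B)=(m,B)\qquad\forall B\in\mathcal Y .
$$
This is the magnetic induction produced by the magnetization $m$. We have
\begin{equation}\label{Bm}
\curl(\mu^{-1}B_m-m)=0,\qquad \|B_m\|\le C\|m\|,\qquad (B_m,k)=(m,B_k).
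\end{equation}
For $B=\curl A$ with $A\in H_0(\curl;\www\Omega)$, let $\mathcal RB$ be the
$\mathcal X_a$-component of $F^*A-A$. By (\ref{hodge}) it depends only on $B$, and
\begin{equation}\label{R}
\curl\mathcal RB=F^\sharp B-B,\qquad \dd a\mathcal RB=0,\qquad
\|\mathcal RB\|_{H^1(\www\Omega)}\le C\|B\|_{\www\Omega}.
\end{equation}
The next proposition is all that we shall use of the data.

\begin{proposition}\label{vanish}
If $m\in L^2$ has compact support in $W$, then $\mathcal RB_m=0$ in $W$.
\end{proposition}

{\bf Proof.} First let $m\in C_0^\infty(D)$, and take $E\in\mathcal X_a(\www\Omega)$
with $\curl E=B_m$. In $\Omega$ we have $E=E_1^f$, where
$f=\nu\times E|_{\partial\Omega}$ is smooth and supported in $\www\Gamma$. By
(\ref{sdata}) and unique continuation, $H_1^f=H_2^f$. Thus $\curl E_2^f=B_m$ in
$\Omega$. The field $e=F^*E_2^f-E_1^f$ has zero tangential trace on
$\partial\Omega$. The field $ae=F^\sharp(a_2E_2^f)-a_1E_1^f$ is divergence-free, and
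its normal trace vanishes on $\www\Gamma$ by (\ref{sdata}). Hence the extension of
$e$ by zero lies in $\mathcal X_a(\www\Omega)$, and its curl is $F^\sharp B_m-B_m$.
So it equals $\mathcal RB_m$. Since $\curl\mathcal RB_m=0$ in $W$, unique
continuation from $D$ gives $\mathcal RB_m=0$ in $W$.

Next fix $k\in C_0^\infty(W)$, and define $B^*\in\mathcal Y$ by
$(\mathcal RB,k)=(\mu^{-1}B,B^*)$ for all $B\in\mathcal Y$. If $A\in C_0^\infty(W)$,
then $F^*A=A$ and $\mathcal R\curl A=0$. Hence $\curl\mu^{-1}B^*=0$ in $W$. Since
$(\mathcal RB_m,k)=(m,B^*)$, the first part shows that $B^*=0$ in $D$. Therefore
$B^*=0$ in $W$, which proves the proposition. $\blacksquare$

\medskip
For a positive definite matrix $M$ we put $N_M=Me_3/M_{33}$ and
$M'_{jk}=M_{jk}-M_{j3}M_{k3}/M_{33}$ for $j,k\in\{1,2\}$. Then
\begin{equation}\label{schur}
Mn=(M'n',0)+M_{33}(N_M\cdot n)N_M,\qquad Mn\cdot n=M'n'\cdot n'+M_{33}(N_M\cdot n)^2 .
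\end{equation}
The matrix $(M')^{-1}$ is the upper left block of $M^{-1}$. So the plane $x_3=0$
is optic if and only if $a'$ and $\mu'$ are proportional.

\begin{proposition}\label{bdry}
Let $p\in\partial\Omega\cap\www\Omega$, and suppose that the tangent plane at $p$ is
not optic. Then $D(F|_{\overline\Omega})(p)=I$. In particular, $F\in C^{1,1}$ near
$p_0$.
\end{proposition}

{\bf Proof.} We take coordinates in which $p=0$ and $D$ is locally $\{x_3<0\}$. The
derivative in question has the form $Lx=x+x_3Y$ with $1+Y_3>0$. Let $m=ge_3$, where
$g\in C_0^\infty(\{x_3<0\})$ and $\int g\,dx\ne0$. We put $m_r=m(\cdot/r)$ and
$$
B^r(x)=B_{m_r}(rx),\qquad e^r(x)=r^{-1}(\mathcal RB_{m_r})(rx).
$$
By (\ref{Bm}), (\ref{R}) and the Sobolev inequality, $B^r$ and $\nabla e^r$ are
bounded in $L^2(\BB_{c/r})$, and $e^r$ is bounded in $L^6(\BB_{c/r})$. Let $B,e$ be
weak limits as $r\to0$, and let $a,\mu$ denote the values at $0$. Then
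$B=\mu(m+\nabla u)$, where $u$ is the decaying solution of $P_\mu u=-\dd\mu m$. By
Proposition \ref{vanish},
$$
e=0\ \mbox{ for }x_3<0,\qquad \dd ae=0,\qquad
\curl e=w:={\bf 1}_{\{x_3>0\}}(L^\sharp B-B)\quad\mbox{in }\R^3 .
$$

For $\xi'\in\R^2\setminus\{0\}$ we define $\zeta=(\xi',\zeta_3)$ and $\xi=(\xi',\xi_3)$ by
$$
\mu\zeta\cdot\zeta=0,\quad\im\zeta_3>0,\qquad a\xi\cdot\xi=0,\quad\im\xi_3<0 .
$$
For $x_3>0$ the Fourier transform of $u$ in $x'$ is
$-\frac12\widehat g(\zeta)e^{i\zeta_3x_3}$. The transforms of $B$ and $L^\sharp B$ are
therefore $-\frac i2\widehat g(\zeta)$ times
$$
\mu\zeta\,e^{i\zeta_3x_3}\qquad\mbox{and}\qquad
\big((1+Y_3)\mu\zeta-(\mu\zeta)_3Y\big)e^{i(\zeta_3+Y\cdot\zeta)x_3}.
$$
Here $(\mu\zeta)_3\ne0$, and $\widehat g(\zeta)\ne0$ for small $\xi'$. So the
Fourier--Laplace transform of $w$ is $\widehat w(\xi)=c_1\mu\zeta+c_2Y$ with
$c_2\ne0$. By Hardy's inequality, $\widehat e(\xi)$ is defined for almost all $\xi'$,
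and $i\xi\times\widehat e=\widehat w$, $a\xi\cdot\widehat e=0$. It follows that
$a\xi\times\widehat w(\xi)=0$. Taking the product with $\mu\zeta$ and using
homogeneity, we find
\begin{equation}\label{det}
\det(Y,\mu\zeta,a\xi)=0\qquad\forall\xi'\ne0 .
\end{equation}

By (\ref{schur}), $\mu\zeta=(\mu'\xi',0)+iq_\mu N_\mu$ and
$a\xi=(a'\xi',0)-iq_aN_a$, where $q_M=(M_{33}M'\xi'\cdot\xi')^{1/2}$. The imaginary
part of (\ref{det}) reads
$$
q_\mu\det(Y,N_\mu,(a'\xi',0))=q_a\det(Y,(\mu'\xi',0),N_a).
$$
The determinants are linear in $\xi'$, while $q_\mu^2$ and $q_a^2$ are
non-proportional and irreducible over $\R$. Hence both determinants vanish
identically, and $Y=Y_3N_\mu$. The real part of (\ref{det}) now reads
$Y_3\det(\mu'\xi',a'\xi')=0$. Thus $Y=0$. $\blacksquare$

\section{\bf Step 3: Construction of complex geometric optics solutions.}

We call a smooth real function $\rho$ a {\it weight for $M$} on a closed ball if
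$\nabla\rho\ne0$ there and
\begin{equation}\label{pc}
\rho''Z\cdot\overline Z+\frac12\re\sum_{k=1}^3(\partial_kM\zeta\cdot\zeta)\overline{Z_k}>0
\quad\mbox{whenever }\re\zeta=\nabla\rho,\ Z=M\zeta,\ Z\cdot\zeta=0 .
\end{equation}
This condition is stable under small perturbations of $M$ in $C^1$ and of $\rho$ in
$C^2$. By Theorem 8.3.1 of \cite{H}, it implies the Carleman estimate
\begin{equation}\label{carl}
\tau^{3/2}\|e^{\tau\rho}w\|+\tau^{1/2}\|e^{\tau\rho}\nabla w\|\le C\|e^{\tau\rho}P_Mw\|,
\qquad\tau\ge\tau_0,
\end{equation}
for $w\in H^2$ with compact support in the open ball. By duality, for $g\in L^2$ and
$\tau\ge\tau_0$ the equation $P_Mw=g$ has a solution in the ball with
\begin{equation}\label{solv}
\|e^{-\tau\rho}w\|\le C\tau^{-3/2}\|e^{-\tau\rho}g\|.
\end{equation}
The Caccioppoli inequality then bounds $\|e^{-\tau\rho}\nabla w\|$ on any smaller ball
by $C\tau^{-1/2}\|e^{-\tau\rho}g\|$.

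\begin{proposition}\label{weights}
Let $\mu^0,a^0$ be constant tensors, let $L$ be a real matrix, and let
$n,\ell\in\R^3$ satisfy
\begin{equation}\label{sep}
\ell\cdot\mu^0n>0>\ell\cdot La^0L^Tn .
\end{equation}
Let $R>0$ and $y_0\in\BB_R$. We put $x_0=Ly_0$ and
\begin{equation}\label{rho}
\rho_1(x)=n\cdot(x-x_0)\,\big(1+\theta\,\ell\cdot(x-x_0)\big),\qquad
\rho_2(y)=-\rho_1(Ly)-\theta^{3/2}|y-y_0|^2 .
\end{equation}
For all small $\theta>0$, uniformly in $y_0$, the function $\rho_1$ is a weight for
$\mu^0$ and the function $\rho_2$ is a weight for $a^0$ on $\overline{\BB_R}$.
\end{proposition}

{\bf Proof.} In (\ref{pc}) we have $Z\cdot\nabla\rho=M\nabla\rho\cdot\nabla\rho$ and
$|Z|\le C|\nabla\rho|$. Since $\nabla\rho_1=n+O(\theta)$, the left-hand side of
(\ref{pc}) for $\rho_1$ is
$$
2\theta\re\big[(n\cdot Z)(\ell\cdot\overline Z)\big]
=2\theta(\mu^0n\cdot n)(\ell\cdot\mu^0n)+O(\theta^2)>0 .
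$$
Similarly $\nabla\rho_2=-L^Tn+O(\theta)$, where $L^Tn\ne0$ by (\ref{sep}). For $\rho_2$
we obtain
$$
-2\theta(a^0L^Tn\cdot L^Tn)(\ell\cdot La^0L^Tn)+O(\theta^{3/2})>0 .\qquad\blacksquare
$$

The next construction is the one in H\"ormander's proof of non-solvability
\cite[Chapter VI]{H}.

\begin{proposition}\label{cgo}
Let $\rho$ be a weight for $M$ on $\overline{\BB_R}$. Let $y_0\in\BB_{R-1}$ and
$\zeta\in\C^3$ satisfy $\rho(y_0)=0$, $\re\zeta=\nabla\rho(y_0)$ and
$M(y_0)\zeta\cdot\zeta=0$. Then there are a polynomial $\Phi$ of degree at most two
and a cut-off function $\chi_0$, equal to one near $y_0$ and with arbitrarily small
support, such that
$$
\Phi(y_0)=0,\qquad\nabla\Phi(y_0)=\zeta,\qquad
\re\Phi\le\rho-c|x-y_0|^2\ \mbox{ on }\supp\chi_0
$$
with $c>0$. For $w=\chi_0e^{\tau\Phi}$ there are solutions of $P_Mu=0$ in $\BB_R$ such
that, as $\tau\to+\infty$,
\begin{equation}\label{asy}
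\|e^{-\tau\rho}u\|_{\BB_{R-1}}=O(\tau^{-3/4}),\qquad
\|e^{-\tau\rho}(\nabla u-\tau\zeta w)\|_{\BB_{R-1}}=O(\tau^{-1/4}).
\end{equation}
The same bounds hold with $w$ in place of $u$.
\end{proposition}

{\bf Proof.} Let $Z=M(y_0)\zeta$ and $b_k=-\frac12\partial_kM(y_0)\zeta\cdot\zeta$. By
(\ref{pc}) there is $c>0$ such that $S_1=\rho''(y_0)-4cI$ satisfies
$S_1Z\cdot\overline Z=\re(b\cdot\overline Z)$. Then $b'=-i(b-S_1Z)$ satisfies
$\re b'\cdot\im Z=\im b'\cdot\re Z$. The vectors $\re Z$ and $\im Z$ are linearly
independent, so there is a real symmetric matrix $S_2$ with $S_2Z=b'$. We take
$\Phi''=S_1+iS_2$. Then $\Phi''Z=b$, which means that
$M\nabla\Phi\cdot\nabla\Phi=O(|x-y_0|^2)$. Consequently
$$
|e^{-\tau\rho}P_Mw|\le C(\tau^2|x-y_0|^2+\tau)e^{-c\tau|x-y_0|^2},\qquad
\|e^{-\tau\rho}P_Mw\|=O(\tau^{1/4}).
$$
The bounds for $w$ are immediate. We obtain $u$ by subtracting from $w$ the solution
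(\ref{solv}) with the right-hand side $P_Mw$. $\blacksquare$

\section{\bf Step 4: Localization.}

In this step we fix a point of $\www\Omega$ and coordinates centered at it, and we
assume:
\begin{equation}\label{H}
\mbox{near $0$, the set $\{x_3<0\}$ lies in $W$ and $F\in C^{1,1}$.}
\end{equation}
We put $a^0=a(0)$, $\mu^0=\mu(0)$, $X=F-\id$ and $F_t=\id+tX$. Then $X=0$ for $x_3\le0$,
and $|X|\le Cx_3^2$. For a smooth divergence-free field $B$, let
$$
QB(y)=\int_0^1DF_t(y)^T\big[B(F_t(y))\times X(y)\big]dt .
$$
If $B=\curl A$, then Cartan's homotopy formula gives
\begin{equation}\label{homot}
QB=F^*A-A-\nabla\int_0^1(A\circ F_t)\cdot X\,dt,\qquad \curl QB=F^\sharp B-B .
\end{equation}
For a solution of $P_\mu u=0$ we put $Su=-\dd aQ(\mu\nabla u)$. This function vanishes
for $y_3<0$. Near any point $y$ it is bounded by the $L^2$ norm of $u$ on any fixed
neighborhood of the segment $[y,F(y)]$.

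\begin{proposition}\label{cone}
There are $\kappa\in(0,\frac18)$ and $r_0>0$ with the following property. Let $p_3=0$,
$|p|\le r_0$ and $0<r\le r_0$, and let $P_\mu u=0$ in $\BB(p,4r)$. Then the Cauchy problem
\begin{equation}\label{cauchy}
P_a\varphi=Su\quad\mbox{in }\BB(p,\kappa r),\qquad\varphi=0\quad\mbox{for }y_3<0
\end{equation}
has a unique solution in $H^1$. For each $t\in(0,r)$ it satisfies
$$
\|\varphi\|_{H^1(\BB(p,\kappa r))}\le C(r,t)\,\mathcal N,\qquad
\mathcal N=\|u\|_{\BB(p,4r)\cap\{x_3>-t\}} .
$$
\end{proposition}

{\bf Proof.} Uniqueness follows from unique continuation. In this proof the balls
$\BB_s$ are centered at $p$, and $C$ may depend on $r$ and $t$.

By the Poincar\'e lemma, $\mu\nabla u=\curl A$ in $\BB_{4r}\cap\{x_3>-t\}$, where $A$ is
bounded by $C\mathcal N$ on compact subsets. Let $\chi$ be a cut-off function supported
in $\BB_{3r}\cap\{x_3>-t/2\}$ and equal to one on $\BB_{2r}\cap\{x_3>-t/3\}$. We put
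$$
m=\mu^{-1}\curl(\chi A)-\nabla(\chi u).
$$
Then $B_m=\curl(\chi A)$ and $\|m\|\le C\mathcal N$. Moreover $m=m'+m''$, where $m'$ is
the restriction of $m$ to $\Sigma=\BB_{3r}\setminus\BB_{2r}$ and $m''$ has compact support
in $W$.

We move the source $m'$ into the ball $O=\BB(p-\frac52re_3,\frac r4)\Subset W$ by
quantitative Runge approximation (cf.\ \cite{RS}). For $k\in L^2(\BB_r)$ we have
$B_k=\mu\nabla w$ with $P_\mu w=0$ in $\BB_{4r}\setminus\overline{\BB_r}$. The propagation
of smallness \cite{ARRV} gives
$\|B_k\|_\Sigma\le C\|B_k\|_O^{\alpha}\|B_k\|_{\BB_{4r}}^{1-\alpha}$. By rescaling,
$\alpha\in(0,1)$ is independent of $p$ and $r$. Hence, with $\beta=(1-\alpha)/\alpha$,
$$
|(m',B_k)|\le C\mathcal N\big(e^{\beta j}\|B_k\|_O+e^{-j}\|k\|\big),\qquad j=0,1,2,\dots
$$
By the Hahn--Banach theorem and the symmetry in (\ref{Bm}), there are $m_j\in L^2(O)$ with
$$
\|m_j\|\le Ce^{\beta j}\mathcal N,\qquad\|B_{m_j}-B_{m'}\|_{\BB_r}\le Ce^{-j}\mathcal N .
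$$

Let $B^j=B_{m_j+m''}$. In $\BB_r$ the field $B^j-B_m=B_{m_j}-B_{m'}$ has the form
$\mu\nabla w$ with $P_\mu w=0$. If $r_0$ is small, then the segments $[y,F(y)]$ with
$y\in\BB_{r/2}$ and $y_3\ge0$ lie in $\BB_{3r/4}\cap\{x_3\ge0\}$, where $B_m=\mu\nabla u$.
By (\ref{R}), (\ref{homot}) and Proposition \ref{vanish}, we have
$\mathcal RB^j=QB^j+\nabla\varphi_j$ in $\BB_{r/2}$, with $\varphi_j=0$ for $y_3<0$ and
$$
\|\varphi_j\|_{H^1(\BB_{r/2})}\le Ce^{\beta j}\mathcal N,\qquad
\|P_a\varphi_j-Su\|_{\BB_{r/2}}\le Ce^{-j}\mathcal N .
$$

We rescale at $p$ by $r$. For a large $\lambda$, independent of $p$ and $r$, the function
$\rho=e^{-\lambda(y_3+|y|^2)}-1$ is a weight for $a$ on $\{|y|\le\frac14\}$. Where $y_3\ge0$
we have $\rho\le0$, and $\rho\le-c_1<0$ if in addition $|y|\ge\frac18$. Also
$\rho\ge-c_2|y|$. We apply (\ref{carl}) to a cut-off of $\varphi_{j+1}-\varphi_j$ and obtain
$$
\|\varphi_{j+1}-\varphi_j\|_{H^1(|y|<\kappa)}\le
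Ce^{c_2\kappa\tau}\big(e^{-j}+e^{\beta j-c_1\tau}\big)\mathcal N .
$$
We take $\tau=(\beta+1)j/c_1$ and choose $\kappa$ with $2c_2\kappa(\beta+1)\le c_1$. Then
the right-hand side is at most $Ce^{-j/2}\mathcal N$ for large $j$. The limit of $\varphi_j$
is the required solution. $\blacksquare$

\medskip
Let $\mathcal H$ be the space of solutions of $P_\mu u=0$ in $\BB_{4r_0}$. For
$u\in\mathcal H$, let $Tu$ be the solution of (\ref{cauchy}) in $\BB_{\kappa r_0}$. We say
that a compact set $K\subset\BB_{4r_0}$ {\it carries} a point $y\in\BB_{\kappa r_0}$ if for
every neighborhood $U$ of $K$ there are a neighborhood $V$ of $y$ and a constant $C$ such
that
$$
\|Tu\|_{H^1(V)}\le C\|u\|_U\qquad\forall u\in\mathcal H .
$$
By Proposition \ref{cone}, the set $\{y\}$ carries $y$ if $y_3\le0$. For small $y$ with
$y_3>0$ we take $p=(y',0)$ and $r=2y_3/\kappa$, and we find that
\begin{equation}\label{K0}
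y+y_3K_0\ \mbox{ carries }y,\qquad K_0=\{z;\ |z+e_3|\le8/\kappa,\ z_3\ge-1\}.
\end{equation}

\begin{proposition}\label{inter}
If two compact convex sets $K_1,K_2$ contain $y$ and carry $y$, then $K_1\cap K_2$
carries $y$.
\end{proposition}

{\bf Proof.} Let $U$ be a neighborhood of $K_1\cap K_2$, and let $\chi\in C_0^\infty(U)$ be
equal to one near $K_1\cap K_2$. We choose smooth $\chi_1,\chi_2$ with $\chi_1+\chi_2=1$ on
$\supp\nabla\chi$ and $\chi_j=0$ on a convex neighborhood $U_j$ of $K_j$. We may assume that
$\chi=1$ on $U_1\cap U_2$. For $u\in\mathcal H$, let $u_j\in H^1_0(\BB_{4r_0})$ solve
$P_\mu u_j=\chi_jP_\mu(\chi u)$. Then $u_1+u_2=\chi u$ and $\|u_j\|\le C\|u\|_U$. The function
equal to $u-u_1$ in $U_1$ and to $u_2$ in $U_2$ is a solution in the star-shaped set
$U_1\cup U_2$. It is therefore a limit of functions $w_k\in\mathcal H$. For neighborhoods
$U_j'\Subset U_j$ of $K_j$ and a suitable $V$ we have
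$$
\|Tu\|_{H^1(V)}\le C\big(\|u-w_k\|_{U_1'}+\|w_k\|_{U_2'}\big).
$$
The right-hand side tends to $C(\|u_1\|_{U_1'}+\|u_2\|_{U_2'})$. $\blacksquare$

\medskip
The next proposition is the main point of this step. It replaces $K_0$ by an arbitrarily
small ball.

\begin{proposition}\label{thin}
Assume (\ref{H}), and let the plane $x_3=0$ be not optic at $0$. Then for every $\eta>0$
the ball $\overline{\BB(y,\eta y_3)}$ carries $y$ for all sufficiently small $y$ with $y_3>0$.
\end{proposition}

{\bf Proof.} We write $K^\eta$ for the closed $\eta$-neighborhood of $K$. Let $\mathcal K$ be
the family of compact convex sets $K\ni0$ such that, for every $\eta>0$, the set $y+y_3K^\eta$
carries $y$ for all sufficiently small $y$ with $y_3>0$. It contains $K_0$, and it is closed
under finite intersections by Proposition \ref{inter}. By compactness, the intersection $K$
of all its members also belongs to $\mathcal K$. We have to show that $K=\{0\}$. Let
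$$
h(n)=\max_{z\in K}n\cdot z,\qquad
J(n)=\frac{a^0(n+h(n)e_3)\cdot(n+h(n)e_3)}{\mu^0n\cdot n}.
$$
In the first two parts of the proof we show that
\begin{equation}\label{J}
\nabla J(n)=0\quad\mbox{if $h(n)>0$ and $h$ is twice differentiable at $n$.}
\end{equation}

{\it 1. Choice of the weights.} Suppose that (\ref{J}) fails at $n$. Let $Y=\nabla h(n)$ and
$Ly=y+y_3Y$. Then $Y\cdot n=h(n)$, so that $Y\ne0$ and $L^Tn=n+h(n)e_3$. A computation gives
$$
\nabla J(n)=\frac{2\,(La^0L^Tn-J(n)\mu^0n)}{\mu^0n\cdot n}.
$$
This vector is nonzero and orthogonal to $n$. Hence $La^0L^Tn$ and $\mu^0n$ are linearly
independent, and we can choose $\ell$ as in (\ref{sep}).

Let $V=\BB(e_3,\frac12)$, and take $R$ such that $y+y_3K^1\subset\BB_{R-1}$ for
$y\in\overline V$. We define $\rho_1,\rho_2$ by (\ref{rho}) with $y_0=e_3$ and $x_0=e_3+Y$.
For small $\xi$ we have $h(n+\xi)\le h(n)+Y\cdot\xi+C|\xi|^2$. Taking for $\xi$ a small multiple
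of $z-Y$, we find
$$
n\cdot(z-Y)\le-c|z-Y|^2\qquad\forall z\in K .
$$
Let $y\in\overline V$, $x\in y+y_3K$ and $w=x-Ly$. Then $n\cdot w\le-c|w|^2$ with a new $c>0$, and
$$
\rho_1(x)+\rho_2(y)\le-c|w|^2+C\theta\big(|w|\,|y-e_3|+|w|^2\big)-\theta^{3/2}|y-e_3|^2 .
$$
We fix $\theta$ so small that Proposition \ref{weights} applies, that
$|\theta\ell\cdot(x-x_0)|\le1$ on $\BB_R$, and that for some $c'>0$
\begin{equation}\label{barrier}
\rho_1(x)+\rho_2(y)\le-c'\big(|x-Ly|^2+|y-e_3|^2\big),\qquad y\in\overline V,\ x\in y+y_3K .
\end{equation}

Next we fix a small $\delta>0$ with two properties. First, the right-hand side of
(\ref{barrier}) is at most $-7\delta$ if $|y-e_3|\ge\frac14$ or if $x=y$. This is possible
because $Y\ne0$. Second, the component $V'$ of $\BB(e_3,\frac14)\cap\{\rho_2>-\delta\}$ which
contains $e_3$ also contains a point $y_1$ with $\rho_2(y_1)>6\delta$. This is possible because
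$\rho_2(e_3)=0$ and $\nabla\rho_2(e_3)\ne0$. Finally we fix $\eta\in(0,1)$ such that the passage
from $K$ to $K^\eta$ increases the left-hand side of (\ref{barrier}) by at most $\delta$.

{\it 2. Reduction of $K$.} Let $y^*$ be a point with $y_3^*>0$. We rescale at $((y^*)',0)$ by
$y_3^*$, so that $y^*$ becomes $e_3$. If $y^*$ is sufficiently small, then $\rho_1$ and $\rho_2$
are weights for $\mu$ and $a$ on $\overline{\BB_R}$. Moreover, for all $y\in\overline V$ the set
$y+y_3K^\eta$ carries $y$, and $|X(y)|\le\eta y_3$. Therefore:

(a) each $y\in\overline V\setminus\BB(e_3,\frac14)$ is carried by a subset of
$\BB_{R-1}\cap\{\rho_1\le-\rho_2(y)-6\delta\}$;

(b) for each $y\in\overline V$ the segment $[y,F(y)]$ lies in
$\BB_{R-1}\cap\{\rho_1\le-\rho_2(y)-6\delta\}$;

(c) the point $y_1$ is carried by a subset of $\BB_{R-1}\cap\{\rho_1\le-5\delta\}$.

We claim that $K'=\overline{\BB_R}\cap\{\rho_1\le-\delta\}$ carries $e_3$. Let $U$ be a
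neighborhood of $K'$, let $u\in\mathcal H$, and put $\mathcal N=\|u\|_U$. Let $\chi$ be a smooth
function equal to one for $\rho_1\le-3\delta$ and to zero for $\rho_1\ge-2\delta$. We apply
(\ref{solv}) to $g=P_\mu(\chi u)$ with $\tau=j$, and then the Runge theorem. This gives
$u_j\in\mathcal H$, $j\ge j_0$, with
\begin{equation}\label{uj}
\|e^{-j\rho_1}(u_j-\chi u)\|_{\BB_{R-1}}\le Ce^{3\delta j}\mathcal N .
\end{equation}
So $d_j=u_{j+1}-u_j$ satisfies $\|e^{-j\rho_1}d_j\|_{\BB_{R-1}}\le Ce^{3\delta j}\mathcal N$.
By (a), (b) and a finite covering,
$$
\big\|e^{j\rho_2}(|Td_j|+|\nabla Td_j|)\big\|_{V\setminus\BB(e_3,1/4)}
+\|e^{j\rho_2}Sd_j\|_V\le Ce^{-2\delta j}\mathcal N .
$$
Since $P_aTd_j=Sd_j$, estimate (\ref{carl}) with the weight $\rho_2$ gives
$\|Td_j\|_{H^1(V')}\le Ce^{-\delta j}\mathcal N$. Also
$\|Tu_{j_0}\|_{H^1(V)}\le C\|u_{j_0}\|_{\BB_{R-1}}\le C\mathcal N$. Hence $Tu_j$ converges in
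$H^1(V')$ to a function $\varphi$ with $\|\varphi\|_{H^1(V')}\le C\mathcal N$.

By (\ref{uj}), $u_j\to u$ locally in $\BB_{R-1}\cap\{\rho_1<-3\delta\}$. Thus (b) implies that
$P_a\varphi=Su$ in $V'$, and (c) implies that $\varphi=Tu$ near $y_1$. By unique continuation,
$\varphi=Tu$ in $V'$. This proves the claim.

On $K'$ we have $n\cdot(x-x_0)\le-\delta/2$. So $K'-e_3$ is contained in the convex set
$$
\{z;\ |z+e_3|\le R,\ n\cdot z\le h(n)-\delta/2\}.
$$
This set contains $0$ because $\rho_1(e_3)\le-7\delta$, and it does not depend on $y^*$. Hence it
belongs to $\mathcal K$ and contains $K$. This contradicts the definition of $h(n)$, and
(\ref{J}) is proved.

{\it 3. The shape of $K$.} Suppose that $K$ contains a point $z\ne0$. Let $\mathcal O$ be the
component of $\{h>0\}$ which contains the half-space $\{n\cdot z>0\}$. The function $J$ is locally
Lipschitz in $\mathcal O$, and $h$ is twice differentiable almost everywhere by Alexandrov's
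theorem. By (\ref{J}), $J$ equals a constant $c_*$ on $\mathcal O$. With $N=N_{a^0}$, formula
(\ref{schur}) gives
$$
(h(n)+N\cdot n)^2=\Theta(n):=\frac{c_*\mu^0n\cdot n-(a^0)'n'\cdot n'}{a^0_{33}}
\qquad\mbox{on }\mathcal O .
$$
The quadratic form $\Theta$ is nonnegative on a half-space, and hence everywhere. This forces
$c_*>0$ and $\Theta(e_3)>0$. Since the plane $x_3=0$ is not optic, $c_*(\mu^0)'\ne(a^0)'$. By
(\ref{schur}) the rank of $\Theta$ is then at least two. So the zeros of $\Theta$ do not
disconnect $\mathcal O$, and $-\sqrt\Theta$ is not convex on any open set. It follows that
$$
h=h_1:=\sqrt\Theta-N\cdot n\qquad\mbox{on }\mathcal O .
$$
On $\partial\mathcal O$ we have $h_1=h=0$, so $\mathcal O$ is a component of $\{h_1>0\}$. Now $h_1$
is the support function of an ellipsoid $\mathcal E$ of dimension two or three. The set $\{h_1>0\}$
is the union of the half-spaces $\{n\cdot\www z>0\}$ with $\www z\in\mathcal E\setminus\{0\}$. It is
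connected because $\mathcal E$ does not lie on a line. Therefore $\mathcal O=\{h_1>0\}\ni-e_3$, and
$$
h(-e_3)=\sqrt{\Theta(e_3)}+1>1 .
$$
This is impossible, since $K\subset K_0\subset\{z_3\ge-1\}$. $\blacksquare$

\section{\bf Step 5: End of the proof.}

\begin{proposition}\label{local}
Assume (\ref{H}). Let the point $0$ be biaxial and the plane $x_3=0$ be not optic at $0$.
Then $F=\id$ near $0$.
\end{proposition}

{\bf Proof.} Suppose that $X$ does not vanish identically near $0$.

{\it 1. Common null vectors.} At a biaxial point there is a real basis in which the forms
$\mu\zeta\cdot\zeta$ and $a\zeta\cdot\zeta$ are $\sum\zeta_k^2$ and $\sum\alpha_k\zeta_k^2$, with
$\alpha_1<\alpha_2<\alpha_3$. Both forms vanish at
$$
\zeta^\pm=\big(\sqrt{\alpha_3-\alpha_2},\ i\sqrt{\alpha_3-\alpha_1},\ \pm\sqrt{\alpha_2-\alpha_1}\big).
$$
We use the six vectors $\zeta=\pm\zeta^+,\ \pm\zeta^-,\ \pm(1+i)\zeta^+$, chosen to depend
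continuously on the point near $0$. Their real parts $n$ span $\R^3$. So there is $c_0>0$ such
that, at each point near $0$ and for each $Y\in\R^3$, one of them satisfies $n\cdot Y\le-c_0|Y|$.

For each of the six vectors $n$ at the point $0$, the vectors $\mu^0n$ and $a^0n$ are linearly
independent. We choose $\ell$ satisfying (\ref{sep}) with $L=I$, and a point $q$ with
$n\cdot(x-q)\ge2$ for $x\in\BB_2$. We take $R>3$ such that the six points $q$ lie in $\BB_{R-1}$.

We rescale at $0$ by $r$. For $y_0\in\overline{\BB_{1/4}}$ we define $\rho_1,\rho_2$ by (\ref{rho})
with $L=I$, $n=\re\zeta(y_0)$ and the corresponding $\ell$. We first fix $\theta$ small. Then for all
small $r$, all such $y_0$ and all six choices, $\rho_1$ and $\rho_2$ are weights for $\mu$ and $a$ on
$\overline{\BB_R}$, and
\begin{equation}\label{grad}
|\nabla\rho_1(\www x)-n|\le c_0/2,\qquad\nabla\rho_1(\www x)\cdot(x-q)\ge1
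\qquad\mbox{for }\www x\in\BB_R,\ x\in\BB_2 .
\end{equation}
We have $\rho_1(y)+\rho_2(y)=-\theta^{3/2}|y-y_0|^2$. Hence we can fix $\eta\in(0,\frac12)$,
independent of $r$, such that
\begin{equation}\label{ann}
\rho_1(x)+\rho_2(y)\le-\theta^{3/2}/32\qquad\mbox{if }\tfrac12\le|y|\le1,\ |x-y|\le2\eta .
\end{equation}
For small $r$ and all $y\in\overline{\BB_1}$ we have $|X(y)|\le\eta$, and $\overline{\BB(y,\eta)}$
carries $y$ by Proposition \ref{thin}.

{\it 2. Choice of the point $y_0$.} After rescaling, $|X|+|D^2X|\le\delta$ on $\BB_2$, where
$\delta=O(r)$. Take $y_1\in\BB_{1/8}$ with $X(y_1)\ne0$, and let $y_0$ maximize
$|X(y)|-\sqrt\delta\,|y-y_1|^2$ on $\overline{\BB_1}$. We put
$$
b=|X(y_0)|>0,\qquad s=(b/\sqrt\delta)^{1/2}\le\delta^{1/4}.
$$
Then $|y_0-y_1|\le s$, so $y_0\in\BB_{1/4}$ for small $r$. On $\BB(y_0,s)$ we have
$|X|\le b+4\sqrt\delta s^2=5b$. Taylor's formula gives $|DX(y_0)|\le7b/s=7\delta^{1/4}\sqrt b$, and
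therefore
$$
|X(y)-X(y_0)|\le C\delta^{1/4}\big(b+|y-y_0|^2\big)\qquad\mbox{on }\BB_1 .
$$
We select $\zeta=\zeta(y_0)$ with $n\cdot X(y_0)\le-c_0b$. By (\ref{grad}),
$$
\rho_1(F(y))-\rho_1(y)\le-\frac{c_0b}2+C\delta^{1/4}\big(b+|y-y_0|^2\big).
$$
Here $C$ does not depend on $r$. We now fix $r$ so small that this implies
\begin{equation}\label{gap}
\rho_1(F(y))+\rho_2(y)\le-c_0b/4\qquad\forall y\in\BB_1 .
\end{equation}
From here on only $\tau$ varies.

{\it 3. Asymptotics.} We apply Proposition \ref{cgo} to $(\mu,\rho_1,\zeta)$ and to
$(a,\rho_2,-\zeta)$. We denote the results by $u,w_1,\Phi_1$ and $v,w_2,\Phi_2$, with
$\supp w_j\subset\BB_{1/2}$. By the Runge theorem we may assume that $u\in\mathcal H$.

Since $\mu(y_0)\zeta\cdot\zeta=0$, there is $A_0\in\C^3$ with $\zeta\times A_0=\mu(y_0)\zeta$. At $y_0$
we have
$$
a\zeta\times\mu\zeta=a\zeta\times(\zeta\times A_0)=(a\zeta\cdot A_0)\zeta .
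$$
The eigenvectors of $\mu^{-1}a$ are multiples of real vectors, so the null vector $\zeta$ is not one
of them. Hence
\begin{equation}\label{nonzero}
a(y_0)\zeta\cdot A_0\ne0 .
\end{equation}
The field $B'=\mu\nabla u-\curl(w_1A_0)$ is divergence-free, and
$\|e^{-\tau\rho_1}B'\|_{\BB_{R-1}}=O(\tau^{-1/4})$ by (\ref{asy}). For $x\in\BB_2$ we put
$x_t=q+t(x-q)$ and
$$
A(x)=w_1(x)A_0+\int_0^1t\,B'(x_t)\times(x-q)\,dt .
$$
Then $\curl A=\mu\nabla u$. By (\ref{grad}), $\rho_1(x_t)\le\rho_1(x)-(1-t)$. Thus
\begin{equation}\label{A}
\|e^{-\tau\rho_1}(A-w_1A_0)\|_{\BB_2}\le C\tau^{-1/4}\int_0^1t^{-1/2}e^{-\tau(1-t)}dt=O(\tau^{-5/4}).
\end{equation}

By (\ref{homot}), the equation $P_aTu=Su$ can be written as
$$
\dd a(F^*A-A+\nabla\psi)=0,\qquad\psi=Tu-\int_0^1(A\circ F_t)\cdot X\,dt .
$$
Let $\chi\in C_0^\infty(\BB_1)$ be equal to one on $\BB_{1/2}$. Testing with $\chi v$, we obtain
\begin{equation}\label{ident}
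(aA,\nabla(\chi v))=(aF^*A,\nabla(\chi v))-(\psi,P_a(\chi v)).
\end{equation}
The first term on the right is exponentially small by (\ref{gap}). The function $P_a(\chi v)$ is
supported in $\{\frac12\le|y|\le1\}$. Near each point $y$ of this set, $\psi$ is bounded in $L^2$ by
the norms of $u$ and $A$ on $\BB(y,\frac32\eta)$. So the second term is exponentially small by
(\ref{ann}).

On the other hand, $\rho_1+\rho_2\le0$. Hence (\ref{asy}) and (\ref{A}) give
$$
(aA,\nabla(\chi v))=-\tau\,(a(y_0)\zeta\cdot A_0)\int w_1w_2\,dy+O(\tau^{-1}).
$$
The linear terms of $\Phi_1$ and $\Phi_2$ cancel. So $\Phi_1+\Phi_2$ is a quadratic form in $y-y_0$
with negative definite real part, and $\tau^{3/2}\int w_1w_2\,dy$ has a nonzero limit. By
(\ref{nonzero}), the left-hand side of (\ref{ident}) is of the exact order $\tau^{-1/2}$. This is a
contradiction. $\blacksquare$

\medskip
{\bf Proof of Theorem 2.} Let $\mathcal U$ be the set of biaxial points of $\Omega$. By Propositions
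\ref{bdry} and \ref{local}, $p_0\in W$. Hence $W$ meets $\mathcal U$. Since $\mathcal U$ is dense, it
suffices to show that $\mathcal U\subset W$.

Suppose not, and let $d$ be the distance to $\R^3\setminus W$. Since $\mathcal U$ is connected, there
is an open ball in $W$ whose boundary contains a point $p\in\mathcal U\setminus W$. For any such ball,
the tangent plane at the point of contact is optic. Otherwise we could flatten the sphere, and
Proposition \ref{local} would show that this point lies in $W$.

At a biaxial point there are exactly two optic planes. Their union is the zero set of the form
$a^{-1}-\alpha_2^{-1}\mu^{-1}$, so they depend smoothly on the point. Let $\vartheta(x)$ be the smooth
unit normal to one of these families such that $\vartheta(p)$ points to the center of our ball. For
small $t>0$, the point $p$ is the only nearest point of $\R^3\setminus W$ to $p+t\vartheta(p)$. Let $x$
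be close to $p+t\vartheta(p)$, and let $\www p$ be any nearest point to $x$. Then $\www p$ is close to
$p$. The vector $(x-\www p)/d(x)$ is close to $\vartheta(p)$, and it is normal to an optic plane at
$\www p$. Therefore
$$
x=\www p+d(x)\vartheta(\www p).
$$
For small $t$, the implicit function theorem gives $\www p=\pi(x,d(x))$, where $\pi$ is smooth and
$\pi(\cdot,t)$ is a local diffeomorphism. The Lipschitz function $d$ satisfies
$\nabla d=\vartheta(\pi(x,d))$ almost everywhere, so it is smooth. Then $\pi(\cdot,t)$ maps a piece of
the smooth surface $\{d=t\}$ onto a smooth surface in $\mathcal U\setminus W$. At each of its points
this surface is touched by a ball contained in $W$. Thus it is optic, which contradicts (A2).
$\blacksquare$

\medskip
{\bf Remark.} A homogeneous crystal does not satisfy (A2), but the proof covers it in the following
form. Let $\www\Gamma=\partial\Omega$. Assume that every point of $\overline\Omega$ is biaxial, that no
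open piece of $\partial\Omega$ is optic, and that the plane orthogonal to a fixed vector $e\neq0$ is not
optic at any point of $\overline\Omega$. Then Theorems 1 and 2 remain true. Indeed, we take for $D$ a
full exterior collar. Proposition \ref{bdry} gives $F\in C^{1,1}(\www\Omega)$. If the compact set
$\www\Omega\setminus W$ were nonempty, then Proposition \ref{local} would give a contradiction at a
maximum point of $e\cdot x$ on this set.

\medskip
It remains to justify the word ``generic''.

\begin{proposition}\label{generic}
The regular pairs contain an open dense subset of the set of all pairs of tensors, in the $C^\infty$
topology. The same is true in the set of pairs with a fixed constant $\mu$.
\end{proposition}

{\bf Proof.} The pairs of matrices for which $\mu^{-1}a$ has a triple eigenvalue form a closed
submanifold $Z_1$ of codimension five. Those with exactly two distinct eigenvalues form a submanifold
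$Z_2$ of codimension two, which is closed in the complement of $Z_1$.

Let $Z_3$ be the set of $3$-jets of pairs at the origin with the following property. There is a graph
over a coordinate plane, given by a polynomial of degree at most four with no constant term, on which
the metrics induced by $a^{-1}$ and $\mu^{-1}$ are proportional up to $O(|x|^4)$. Such a polynomial has
$14$ coefficients. For a fixed polynomial and a fixed jet of $\mu$, proportionality means that the
$3$-jets of two functions of two variables vanish. These are $20$ independent linear conditions on the
jet of $a^{-1}$. Hence $Z_3$ and its closure are semialgebraic sets of codimension at least six. All
these codimensions are the same when $\mu$ is a fixed constant.

Consider the pairs which, on $\overline\Omega$, avoid $Z_1$, are transversal to $Z_2$, and have $3$-jets
outside $\overline{Z_3}$. They form an open set, which is dense by Thom's transversality theorem. For
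such a pair the non-biaxial points form a closed submanifold of dimension one or the empty set, which
gives (A1). At a point of an optic surface the $3$-jet would lie in $Z_3$, which gives (A2).
$\blacksquare$

\begin{thebibliography}{99}

\bibitem{ARRV} G. Alessandrini, L. Rondi, E. Rosset and S. Vessella,
\textit{The stability for the Cauchy problem for elliptic equations},
Inverse Problems, {\bf 25} (2009), 123004.

\bibitem{COS} P. Caro, P. Ola and M. Salo,
\textit{Inverse boundary value problem for Maxwell equations with local data},
Comm. Partial Differential Equations, {\bf 34} (2009), 1425--1464.

\bibitem{DEHKN} T. Daud\'e, A. Enciso, B. Helffer, N. Kamran and F. Nicoleau,
\textit{A local-to-global propagation principle for Dirichlet-to-Neumann maps},
arXiv:2606.29233.

\bibitem{DL} R. Dautray and J.-L. Lions,
\textit{Mathematical Analysis and Numerical Methods for Science and Technology, vol. 3},
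Springer-Verlag, Berlin, 2000.

\bibitem{HT} S. Holman and V. Torega,
\textit{Boundary recovery of anisotropic electromagnetic parameters for the time harmonic
Maxwell's equations}, arXiv:2303.06688.

\bibitem{H} L. H\"ormander,
\textit{Linear Partial Differential Operators}, Springer-Verlag, Berlin, 1963.

\bibitem{IY} O. Yu. Imanuvilov and M. Yamamoto,
\textit{Calder\'on problem for Maxwell's equations in the wave guide},
arXiv preprint, April 2014.

\bibitem{KSaU} C. E. Kenig, M. Salo and G. Uhlmann,
\textit{Inverse problems for the anisotropic Maxwell equations},
Duke Math. J., {\bf 157} (2011), 369--419.

\bibitem{KSjU} C. E. Kenig, J. Sj\"ostrand and G. Uhlmann,
\textit{The Calder\'on problem with partial data},
Ann. of Math., {\bf 165} (2007), 567--591.

\bibitem{KLS} Y. Kurylev, M. Lassas and E. Somersalo,
\textit{Maxwell's equations with a polarization independent wave velocity: direct and
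inverse problems}, J. Math. Pures Appl., {\bf 86} (2006), 237--270.

\bibitem{La} M. Lassas,
\textit{The impedance imaging problem as a low-frequency limit},
Inverse Problems, {\bf 13} (1997), 1503--1518.

\bibitem{Lax} P. D. Lax,
\textit{A stability theorem for solutions of abstract differential equations, and its
application to the study of the local behavior of solutions of elliptic equations},
Comm. Pure Appl. Math., {\bf 9} (1956), 747--766.

\bibitem{Ma} B. Malgrange,
\textit{Existence et approximation des solutions des \'equations aux d\'eriv\'ees
partielles et des \'equations de convolution},
Ann. Inst. Fourier, {\bf 6} (1956), 271--355.

\bibitem{OPS} P. Ola, L. P\"aiv\"arinta and E. Somersalo,
\textit{An inverse boundary value problem in electrodynamics},
Duke Math. J., {\bf 70} (1993), 617--653.

\bibitem{O} OpenAI,
\textit{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch},
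preprint, 24 September 2026, github.com/openai/math.

\bibitem{RS} A. R\"uland and M. Salo,
\textit{Quantitative Runge approximation and inverse problems},
Int. Math. Res. Not., (2019), 6216--6234.

\bibitem{We} C. Weber,
\textit{Regularity theorems for Maxwell's equations},
Math. Methods Appl. Sci., {\bf 3} (1981), 523--536.

\end{thebibliography}
\end{document}
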